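\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\tors}{\mathrm{tors}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Gr}{Gr}

\theoremstyle{plain}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
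\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{pp}[subsubsection]{}
\numberwithin{equation}{subsubsection}

\begin{document}

\title{Lefschetz theorems for flat local cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Lefschetz hyperplane theorems for the flat cohomology of local rings of any characteristic, with coefficients in any commutative, finite, flat group scheme $G$. If $(A,\fm)$ is excellent of pure dimension $n$ and $A[1/f]$ is a local complete intersection, then $H^i_\fm(A,G)$ agrees with the pro-system $\{H^i_\fm(A/f^N,G)\}_N$ for $i<n-1$, whatever the singularities along $f=0$. If $A$ has rational singularities in the sense of big Cohen--Macaulay algebras, then the comparison holds in the same range without thickening the hypersurface. We deduce Lefschetz theorems for local Picard and Brauer groups in the critical dimensions $3$ and $4$. We also show that the torsion freeness of the local Picard group, conjectured by Gabber for complete intersections, holds for determinantal and Pfaffian rings of dimension $\ge 3$, in particular, for Cohen--Macaulay rings of codimension $2$ and Gorenstein rings of codimension $3$.
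\end{abstract}

\maketitle
\tableofcontents

\section{The local Lefschetz theorem for flat cohomology}

\subsection{Lefschetz theorems}

A Lefschetz theorem compares the low degree cohomology of a space with that of a hypersurface in it. For the \'etale cohomology of local rings with coefficients of invertible order, such a comparison follows from the affine Lefschetz theorem, conjectured by Grothendieck and proved by Gabber \cite[expos\'e XV]{ILO14}. Purity for complete intersections is one of its consequences. For flat cohomology, \v{C}esnavi\v{c}ius and Scholze \cite[Theorem 1.1.1]{CS24} proved purity without a comparison of this kind: for a complete intersection Noetherian local ring $(R,\fm)$ and a commutative, finite, flat $R$-group $G$,
\begin{equation}\tag{P}\label{purity}
H^i_\fm(R,G)=0\quad\text{for}\quad i<\dim(R).
\end{equation}
Our goal is to supply the comparison. It applies to rings that are far from being complete intersections and whose low degree local cohomology does not vanish. For an ideal $I$ of a local ring $(A,\fm)$, we write $R\Gamma_\fm(A,I;G)$ for the fiber of $R\Gamma_\fm(A,G)\to R\Gamma_\fm(A/I,G)$. The first result is an affine Lefschetz theorem, stated in the form of a vanishing with compact supports.

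\begin{thm}[Theorem \ref{affine-pf}]\label{affine}
Let $(A,\fm)$ be an excellent local ring, let $f\in\fm$, and let $G$ be a commutative, finite, flat $A$-group. Suppose that the local rings of $A[1/f]$ are complete intersections and that each irreducible component of $\Spec(A)$ not contained in $V(f)$ has dimension $\ge n$. Then
\[
\{H^i_\fm(A,f^N;G)\}_{N>0}\quad\text{is pro-zero for}\quad i<n.
\]
\end{thm}

Nothing is assumed about $A$ along $V(f)$, and in this generality the powers of $f$ are needed. For instance, if $A$ is a domain of characteristic $p$ and $f\neq 0$ kills $H^1_\fm(A,\cO)$, then $H^1_\fm(A,f;\alpha_p)\cong H^1_\fm(A,\cO)$. To remove the powers, we use the following condition on a Cohen--Macaulay local ring $A$:
\begin{equation}\tag{$\star$}\label{star}
\text{$A$ is BCM-rational, or is an $F$-injective $\bF_p$-algebra, or has residue characteristic $0$.}
\end{equation}
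Following Ma--Schwede \cite{MS21}, we call $A$ \emph{BCM-rational} if its completion is a normal Cohen--Macaulay ring whose top local cohomology injects into that of each of its big Cohen--Macaulay algebras. Regular rings and excellent $F$-rational rings are examples. So is every excellent local ring that has an $F$-rational quotient by a regular sequence \cite[\S3]{MS21}.

\begin{thm}[Theorem \ref{lefschetz-pf}]\label{lefschetz}
Let $(A,\fm)$ be an excellent Cohen--Macaulay local ring, let $I\subset\fm$ be generated by a regular sequence, and set $R=A/I$ and $d=\dim(R)$. Suppose that the local rings of $\Spec(A)\setminus V(I)$ are complete intersections and that $A$ satisfies \eqref{star}. For every commutative, finite, flat $A$-group $G$,
\[
H^i_\fm(A,G)\to H^i_\fm(R,G)\quad\text{is}\quad
\begin{cases}\text{bijective for } i<d,\\ \text{injective for } i=d.\end{cases}
\]
Without \eqref{star}, the same holds for \'etale $G$, and it holds for every $G$ with $d-1$ in place of $d$.
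\end{thm}

For regular $A$, the bijectivity is \eqref{purity}. The cone over a flag variety is a typical singular $A$ to which the theorem applies. The singularities of $R$ may be arbitrarily bad, and $R$ need not be reduced.

The degree gained by \eqref{star} is the one that controls Picard groups for $d=3$ and Brauer groups for $d=4$. These are the critical dimensions in Gabber's conjectures \cite[Conjectures 2 and 3]{Gab04}, which were settled in \cite[Theorem 1.1.3]{CS24} and correspond to regular $A$ in the next result. We write $U_A$ for the punctured spectrum of a local ring $A$.

\begin{thm}[Theorems \ref{pic-pf} and \ref{br-pf}]\label{picbr}
Let $A$ be a complete Cohen--Macaulay local ring that satisfies \eqref{star}, and let $R=A/I$ be a quotient of dimension $d\ge3$ by a regular sequence.
\begin{enumerate}
\item[(a)] If $A$ is normal, then $\Pic(U_R)_\tors$ embeds into the divisor class group $\Cl(A)$.
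\item[(b)] If the local rings of $\Spec(A)\setminus V(I)$ are complete intersections, then $\Pic(U_A)\to\Pic(U_R)$ is injective with torsion free cokernel, and $\Br(U_A)\to\Br(U_R)$ is bijective for $d\ge4$.
\end{enumerate}
\end{thm}

Part (a) has no complete intersection assumption, so it applies to generic determinantal rings. This extends Gabber's conjecture on Picard groups to degeneracy loci.

\begin{thm}[Theorem \ref{det-pf}]\label{det}
Let $R$ be a Noetherian local ring of dimension $\ge3$ with $\widehat R\cong Q/J$ for a complete regular local ring $Q$. Suppose that either
\begin{enumerate}
\item[(i)] $J$ is the ideal of $(\rho+1)$-minors of an $r\times s$ matrix, with $\rho<r\le s$, and has height $(r-\rho)(s-\rho)$; or
\item[(ii)] $J$ is the ideal of Pfaffians of size $2\rho+2\le r$ of an alternating $r\times r$ matrix and has height $\binom{r-2\rho}{2}$.
\end{enumerate}
Then $\Pic(U_R)_\tors=0$. In particular, this holds if $R$ is Cohen--Macaulay and $J$ has height $2$, and if $R$ is Gorenstein and $J$ has height $3$.
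\end{thm}

The closest earlier work is that of Cotner--Zavyalov \cite{CZ22}. They proved Lefschetz theorems for the flat cohomology of projective schemes over a field, with coefficients defined over that field, under ampleness assumptions that give vanishing of Kodaira type. The purity theorem \eqref{purity} was reproved and extended by Madapusi--Mondal \cite[Theorem 8.3.6]{MM25}. For local Picard groups, the injectivity in Theorem \ref{picbr} and the lifting of torsion of invertible order belong to Grothendieck's theory \cite[expos\'es X--XI]{SGA2}, and injectivity under weaker depth assumptions was studied by Koll\'ar \cite{Kol13} and Bhatt--de Jong \cite{BdJ14}. The new content of Theorems \ref{picbr} and \ref{det} concerns torsion whose order is a power of the residue characteristic.

Our results use \eqref{purity} and do not give a new proof of it. They also fall short of a full flat counterpart of Gabber's affine Lefschetz theorem, in which the complete intersection assumption on $A[1/f]$ would be replaced by pointwise bounds on local cohomology. For this reason we obtain no Brauer group version of Theorem \ref{det}. We do not know whether \eqref{star} is necessary in Theorem \ref{lefschetz}.

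\subsection{An overview of the proofs}

We reverse the order of the \'etale theory and deduce Lefschetz from purity, in the following steps.
\begin{enumerate}
\item The obstruction to an affine local complete intersection being a global one is the class of its cotangent complex in $K_0$. We kill this class by a finite syntomic cover (see \S\ref{sec:cover}). Modifying a conormal module by a nilpotent thickening is an idea from the study of set-theoretic complete intersections, see Ferrand \cite{Fer75} and Boraty\'nski \cite{Bor78}.
\item A cover of $A[1/f]$ need not extend to a flat cover of $A$. We show that cohomology relative to the powers of $f$ descends along it nevertheless (see \S\ref{sec:descent}). The proof is Newton's method, in the manner of Elkik \cite{Elk73}.
\item After passing to the cover, $\Spec(A)$ is a part of a complete intersection that meets the rest only along $V(f)$. Then Theorem \ref{affine} follows from \eqref{purity} (see \S\ref{sec:affine}).
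\item The obstruction to lifting a class from $A/I^k$ to $A/I^{k+1}$ lies in coherent local cohomology. Perfectoid purity makes it vanish over a perfectoid big Cohen--Macaulay algebra, and \eqref{star} then forces it to vanish over $A$ (see \S\ref{sec:critical}). Such injectivity arguments are familiar from the method of Frobenius splitting \cite{MR85}.
\end{enumerate}

\subsection{Notation and conventions}\label{conv}

Complete local rings are Noetherian, and big Cohen--Macaulay algebras are balanced. Cohomology is fppf unless indicated otherwise. We set $\Br(U)=H^2(U,\bG_m)_\tors$. An inverse system is \emph{pro-zero} if each term receives the zero map from some later term. Such systems are stable under subquotients and extensions.

For an ideal $J$ of a ring $A$, a closed $Z\subset\Spec(A)$, and a commutative, finite, locally free $A$-group $G$, we let $R\Gamma_Z(A,J;G)$ be the fiber of $R\Gamma_Z(A,G)\to R\Gamma_Z(A/J,G)$. We compute it using the B\'egueri resolution $0\to G\to E^0\to E^1\to0$ by commutative, smooth, affine groups \cite[\S1.4]{CS24}. For such a smooth group $E$, set $E(J)=\Ker(E(A)\to E(A/J))$, and let $\underline E(J)$ be the \'etale sheaf $T\mapsto E(JT)$. The fppf and the \'etale cohomology of $E$ agree \cite[th\'eor\`eme 11.7]{Gro68}, and points of $E$ lift along surjections of Henselian local rings. Hence
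\begin{equation}\tag{1.3.1}\label{rel}
R\Gamma_Z(A,J;G)\cong R\Gamma_Z\bigl(A_\et,[\underline E^0(J)\to\underline E^1(J)]\bigr).
\end{equation}
For $J^2\subset J'\subset J$, we have $\underline E(J)/\underline E(J')\cong\Lie(E)\otimes_AJ/J'$. Thus, letting $\fg$ be the complex $[\Lie(E^0)\to\Lie(E^1)]$ in degrees $0$ and $1$, we get functorial triangles
\begin{equation}\tag{1.3.2}\label{def}
R\Gamma_Z(A,J^{k+1};G)\to R\Gamma_Z(A,J^k;G)\xrightarrow{\ \delta\ }R\Gamma_Z(\fg\otimes_AJ^k/J^{k+1})\quad\text{for}\quad k\ge1.
\end{equation}
If $G$ is \'etale, then $\fg$ is acyclic.

\section{The affine Lefschetz theorem}

This section proves Theorem \ref{affine}. We build a finite cover in \S\ref{sec:cover}, establish descent along it in \S\ref{sec:descent}, and reduce to purity in \S\ref{sec:affine}.

\subsection{Trivializing the cotangent class on a finite cover}\label{sec:cover}

We first split the conormal module into line bundles and then cancel their classes by adjoining nilpotents.

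\begin{prop}\label{cover}
Let $P$ be a Noetherian ring and let $J\subset P$ be an ideal that is locally generated by a regular sequence and for which $C=P/J$ has connected spectrum. There is a finite, syntomic, faithfully flat $C$-algebra $C'$ such that the class of $L_{C'/P}$ in $K_0(C')$ is an integer multiple of $[C']$.
\end{prop}

\begin{proof}
Set $N=J/J^2$ and choose an $N'$ with $N\oplus N'\cong C^r$ and $r\geq 1$. Let $F$ be the product over $C$ of the schemes of full flags of $N$ and of $N'$, and let $L_1,\dots,L_r$ be the graded pieces of the two universal flags. We call a tensor product of integer powers of the $L_j$ a \emph{monomial}. The bundle $\Omega^1_{F/C}$ is an iterated extension of monomials, and some monomial $\cO(1)$ is very ample over $C$.

By \cite[Theorem 5.1]{GLL15}, on a projective scheme over an affine base some $\cO(k)$ with $k>0$ has a section that does not vanish identically on any positive-dimensional irreducible component of any fiber. We apply this successively, as many times as the relative dimension of $F$, to get sections of line bundles $\cO(k_j)$. Their common zero scheme is finite and surjective over $C$. It is cut out by a regular sequence on each fiber, so it is syntomic over $C$. Write it as $\Spec(C_1)$. In $K_0(C_1)$,
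\begin{equation}\label{class}
[L_{C_1/P}]=-[N]+[\Omega^1_{F/C}]-\textstyle\sum_j[\cO(-k_j)].
\end{equation}

Let $\Lambda$ be the quotient of $\bZ[x_1^{\pm1},\dots,x_r^{\pm1}]$ by the elements $\sigma-\sigma(1,\dots,1)$ with $\sigma$ symmetric. Since $\bigoplus_jL_j$ is trivial over $C_1$, so are its exterior powers. Thus $x_j\mapsto[L_j]$ defines a ring map $\Lambda\to K_0(C_1)$, and, by \eqref{class}, some $\tau\in\Lambda$ maps to $[L_{C_1/P}]$. Write $\Lambda=\bZ\oplus\fa$ with $\fa=(x_1-1,\dots,x_r-1)$. Each $x_j$ is a root of $\prod_i(T-x_i)=(T-1)^r$, so $\fa$ is a nilpotent ideal and a finitely generated abelian group.

For a prime $\ell$, let $\psi^\ell$ be the endomorphism $x_j\mapsto x_j^\ell$ of $\Lambda$. It lifts the Frobenius of $\Lambda/\ell\Lambda$, so it is nilpotent on $\fa/\ell\fa$, and $1-\psi^\ell$ is surjective there. The finitely generated group $\fa/\sum_\ell(1-\psi^\ell)\fa$ is therefore divisible, and hence zero. In addition, the monomials in one orbit of the symmetric group add up to an integer in $\Lambda$. So every element of $\Lambda$ is an integer plus a sum of monomials with \emph{positive} coefficients. Since $1-\psi^\ell$ kills the integers, we conclude that there are monomials $\mu_j$ and primes $\ell_j$ with
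\[
\tau+\textstyle\sum_j(\mu_j-\mu_j^{\ell_j})\in\bZ.
\]
Let $M_j$ be the invertible $C_1$-module that corresponds to $\mu_j$, and let $C'$ be the tensor product over $C_1$ of the algebras $\Sym(M_j)/(M_j^{\otimes\ell_j})$. It is finite, syntomic, and faithfully flat over $C_1$, and $[L_{C'/C_1}]=\sum_j([M_j]-[M_j^{\otimes\ell_j}])$. The transitivity triangle gives the claim.
\end{proof}

\subsection{Descent along finite maps that are flat away from a hypersurface}\label{sec:descent}

We begin with maps that do not change the complement of the hypersurface.

\begin{lem}\label{proiso}
Let $A\to A'$ be a finite map of Noetherian rings that becomes bijective after inverting some $f\in A$. For every closed $Z\subset\Spec(A)$ and every commutative, finite, flat $A$-group $G$, the map $\{H^i_Z(A,f^N;G)\}_N\to\{H^i_Z(A',f^N;G)\}_N$ has pro-zero kernel and cokernel.
\end{lem}

\begin{proof}
There is an $a$ such that, for $N\ge a$, the map $f^NA\to f^NA'$ is injective and its image contains $f^{N+a}A'$. This persists after \'etale base change. For an affine group $E$, the set $E(J)$ consists of the maps of nonunital $A$-algebras from the augmentation ideal of $E$ to $J$. Hence $\underline E(f^NA)\to\underline E(f^NA')$ is injective and its image contains $\underline E(f^{N+a}A')$. Here we view all sheaves on $A_\et$, which is harmless because finite pushforward is exact. It remains to apply \eqref{rel}.
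\end{proof}

\begin{prop}\label{newton}
Let $A$ be a complete local ring, let $f\in A$, and let $A\to A'$ be a finite map that becomes faithfully flat after inverting $f$. Let $A^s$ be the $(s+1)$-fold tensor power of $A'$ over $A$, so that $A^{-1}=A$. For a commutative, smooth, affine $A$-group $E$, consider the augmented \v{C}ech complexes of sheaves on $A_\et$
\[
\cK_N=[\underline E(f^NA^{-1})\to\underline E(f^NA^0)\to\underline E(f^NA^1)\to\cdots].
\]
For each $s$, the system $\{\mathcal H^s(\cK_N)\}_N$ is pro-zero.
\end{prop}

\begin{proof}
Fix an $s\geq -1$. The complex $(A^\bullet,\partial)$ of finite $A$-modules, extended by $A^{-2}=0$, becomes exact after inverting $f$. By the Artin--Rees lemma, there is a $b$ such that, for all $j\ge b$,
\[
\partial(A^s)\cap f^jA^{s+1}\subset\partial(f^{j-b}A^s)\quad\text{and}\quad\Ker(\partial)\cap f^jA^s\subset\partial(f^{j-b}A^{s-1}).
\]
Applying the first inclusion and then the second, we find that, for $M\ge b$,
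\begin{equation}\label{linear}
\{y\in f^MA^s\mid\partial y\in f^{2M}A^{s+1}\}\subset\partial(f^{M-b}A^{s-1})+f^{2M-b}A^s.
\end{equation}
This persists after tensoring with a flat $A$-module. We will show that $\mathcal H^s(\cK_M)\to\mathcal H^s(\cK_{M-b})$ vanishes for $M>2b$. We check this on stalks, so let $O$ be a strict Henselization of a local ring of $A$, and set $O^t=A^t\otimes_AO$. Each $O^t$ is a finite product of strictly Henselian local rings.

If $f$ is a unit in $O$, then the stalk is the augmented \v{C}ech complex of $E$ for the fppf cover $O\to O^0$. It is exact because $H^{>0}(O^t,E)=0$ for all $t\ge-1$.

Suppose that $f$ is not a unit in $O$. The quotient of the stalk of $\cK_M$ by that of $\cK_{2M}$ is then the complex $\Lie(E)\otimes_Af^MO^\bullet/f^{2M}O^\bullet$. Let $z\in E(f^MO^s)$ be a cocycle. By \eqref{linear} tensored with $\Lie(E)\otimes_AO$, the image of $z$ in $\Lie(E)\otimes_Af^{M-b}O^s/f^{2M-2b}O^s$ is a coboundary. So there is an
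\[
e_1\in E(f^{M-b}O^{s-1})\quad\text{with}\quad z-\partial e_1\in E(f^{2M-2b}O^s).
\]
Since $2M-2b>M$, we may repeat this with $z-\partial e_1$ in place of $z$ and obtain elements $e_1,e_2,\dots$ that tend to $0$ $f$-adically. As $E$ is affine, their sum converges over the completion $\widehat O$. Consequently, the functor on $O$-algebras
\[
T\mapsto\{e\in E(f^{M-b}(A^{s-1}\otimes_AT))\mid\partial e=z\}
\]
has an $\widehat O$-point. This functor commutes with filtered direct limits. The ring $O$ is a G-ring \cite[Tag 07QR]{SP}, so, by Popescu's theorem \cite[Tag 07GC]{SP}, the functor has a point over a smooth $O$-algebra that maps to $\widehat O$. That algebra has an $O$-point because $O$ is Henselian. Thus $z$ is a coboundary in the stalk of $\cK_{M-b}$.
\end{proof}

\begin{cor}\label{descent}
In the setting of Proposition \textup{\ref{newton}}, let $\fm$ be the maximal ideal of $A$, let $G$ be a commutative, finite, flat $A$-group, and let $i\in\bZ$. If $\{H^{i-s}_\fm(A^s,f^N;G)\}_N$ is pro-zero for every $s\ge0$, then so is $\{H^i_\fm(A,f^N;G)\}_N$.
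\end{cor}

\begin{proof}
Let $\cK_N$ now be the total complex formed from $E^0\to E^1$, and let $\cK_N^{+}$ be its part with $s\ge0$. The $\cK_N$ are uniformly bounded below and have pro-zero cohomology sheaves, so each $\{H^j_\fm(\cK_N)\}_N$ is pro-zero. By \eqref{rel}, there are exact sequences
\[
H^{i-1}_\fm(\cK_N)\to H^i_\fm(A,f^N;G)\to H^i_\fm(\cK^+_N).
\]
The last term is filtered, compatibly in $N$, by subquotients of the $H^{i-s}_\fm(A^s,f^N;G)$ with $0\le s\le i$.
\end{proof}

\subsection{Reduction to complete intersections}\label{sec:affine}

The case of a free conormal module follows directly from purity.

\begin{lem}\label{free}
Let $Q$ be a complete regular local ring, let $(A,\fm)$ be a quotient $Q/J$, and let $f\in\fm$ be a nonzerodivisor such that the local rings of $A[1/f]$ are complete intersections and $(J/J^2)[1/f]$ is free over $A[1/f]$. For a truncated Barsotti--Tate group $G$ over $A$, the system $\{H^i_\fm(A,f^N;G)\}_N$ is pro-zero for $i<\dim(A)$.
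\end{lem}

\begin{proof}
Lift $f$ to $Q$, and let $h_1,\dots,h_e\in J$ give a basis of $(J/J^2)[1/f]$. The ideal $J[1/f]$ is locally generated by a regular sequence \cite[Tag 09Q1]{SP}, and no minimal prime of $J$ contains $f$. So these primes all have height $e$, and $(f)+J$ has height $e+1$.

We may change the $h_j$ by elements of $J^2$, and we use this to make $f,h_1,\dots,h_e$ a regular sequence. Namely, if $f,h_1,\dots,h_{j-1}$ is regular and $j\le e$, then the associated primes of the ideal it generates have height $j$, so none contains $J^2$. By prime avoidance for cosets, some element of $h_j+J^2$ lies outside all of them.

Set $S=Q/(h_1,\dots,h_e)$. The rings $S$ and $S/f^N$ are complete intersections of dimensions $\dim(A)$ and $\dim(A)-1$. The stack of truncated Barsotti--Tate groups is smooth \cite[th\'eor\`eme 4.4]{Ill85} and $S$ is $J$-adically complete, so $G$ lifts to $S$. By \eqref{purity} applied to $S$ and to $S/f^N$,
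\[
H^i_\fm(S,f^N;G)=0\quad\text{for}\quad i<\dim(A).
\]
The ideal $JS[1/f]$ equals its square, so $S[1/f]\cong A[1/f]\times D$ for some ring $D$. Letting $S'$ be the image of $S$ in $D$, we conclude by applying Lemma \ref{proiso} to $S\to A\times S'$.
\end{proof}

\begin{thm}\label{affine-pf}
For $A$, $f$, $n$, and $G$ as in Theorem \textup{\ref{affine}}, the system $\{H^i_\fm(A,f^N;G)\}_N$ is pro-zero for $i<n$.
\end{thm}

\begin{proof}
By excellence, the assumptions pass to $\widehat A$, and by excision \cite[Theorem 1.2.1]{CS24}, the groups in question do not change. So we assume that $A$ is complete. We fix $n$ and argue by induction on $i$ for all $(A,f,G)$ at once, the case $i<0$ being clear.

We may assume that the order of $G$ is a power of a prime. By Raynaud's theorem \cite[th\'eor\`eme 3.1.1]{BBM82}, the group $G$ embeds into an abelian scheme over $A$, and hence into a truncated Barsotti--Tate group $G'$. The inductive hypothesis for $G'/G$ allows us to replace $G$ by $G'$. We may also assume that $f$ is not nilpotent. By Lemma \ref{proiso}, we may then replace $A$ by its images in the connected factors of $A[1/f]$ to assume that $\Spec(A[1/f])$ is connected.

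Write $A$ as a quotient of a complete regular local ring $Q$, and lift $f$ to $Q$. Proposition \ref{cover} applied to $Q[1/f]\to A[1/f]$ gives a finite syntomic cover $C'$ of $A[1/f]$. After scaling generators of $C'$ by powers of $f$, we find a finite $A$-subalgebra $A'\subset C'$ with $A'[1/f]=C'$. Choose a presentation $A'=Q[x_1,\dots,x_m]/J'$. The $C'$-module $(J'/J'^2)[1/f]$ is projective of class $m[C']-[L_{C'/Q[1/f]}]$, so it is stably free. By adding variables that map to $0$, we arrange that it be free.

The local factors of the tensor powers $A^s$ of $A'$ satisfy the assumptions of the theorem with the same $n$. Indeed, $A^s[1/f]$ is syntomic over $A[1/f]$, so its local rings are complete intersections and its minimal primes lie over minimal primes of $A$, and $A^s$ is finite over $A$. By Corollary \ref{descent} and the inductive hypothesis, it remains to treat the local factors of $A'$ in degree $i$. Each of them has dimension $\geq n$ and is the quotient by $J'$ of a completed local ring of $Q[x_1,\dots,x_m]$, so Lemma \ref{free} applies.
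\end{proof}

\begin{cor}\label{several}
Let $(A,\fm)$ be a complete Cohen--Macaulay local ring, let $I\subset\fm$ be generated by a regular sequence $f_1,\dots,f_c$, and suppose that the local rings of $\Spec(A)\setminus V(I)$ are complete intersections. For every commutative, finite, flat $A$-group $G$, the system $\{H^i_\fm(A,I^k;G)\}_k$ is pro-zero for $i\le\dim(A/I)$.
\end{cor}

\begin{proof}
We induct on $c$, the case $c=0$ being trivial. Set $I'=(f_2,\dots,f_c)$. The ideals $I_{a,b}=(f_1^a)+I'^b$ are cofinal with the powers of $I$, and there are exact sequences
\[
H^i_\fm(A,f_1^a;G)\to H^i_\fm(A,I_{a,b};G)\to H^i_\fm(A/f_1^a,I'^b;G).
\]
Given $(a,b)$, Theorem \ref{affine-pf} gives an $a'\geq a$ for which the transition map from $a'$ to $a$ vanishes on the left term. The inductive hypothesis for $A/f_1^{a'}$ then gives a $b'\geq b$ for which the transition map from $(a',b')$ to $(a',b)$ vanishes on the right term. The transition map from $(a',b')$ to $(a,b)$ vanishes on the middle term.
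\end{proof}

\section{The critical degree}\label{sec:critical}

To pass from the powers of $I$ to $I$ itself, we show that the transition maps in Corollary \ref{several} are surjective. Depth gives this in all degrees but the last, which we treat by comparing with a perfectoid ring. Until Theorem \ref{lefschetz-pf}, we fix a complete Cohen--Macaulay local ring $(A,\fm)$ of dimension $n$ and a regular sequence $f_1,\dots,f_c\in\fm$ with $c\ge1$, and we set
\[
I=(f_1,\dots,f_c),\qquad R=A/I,\qquad d=n-c.
\]
We make no assumption on $\Spec(A)\setminus V(I)$.

\subsection{Vanishing over a perfectoid big Cohen--Macaulay algebra}

\begin{pp}\label{inputs}\textbf{Perfectoid inputs.}
We use the following results from \cite{CS24}. In them, $G$ is a commutative, finite, locally free group of $p$-power order over a ring $S$.
\begin{enumerate}
\item[(1)] If $S$ is perfectoid and a closed $Z\subset V(p)$ lies in the vanishing locus of a regular sequence of length $d$, then $H^i_Z(S,G)=0$ for $i<d$ \cite[Theorem 1.1.5]{CS24}.
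\item[(2)] Suppose that $f_1,\dots,f_c,a_1,\dots,a_d$ is a regular sequence in $S$ that vanishes on $Z$ and that the $f_j$ have $p^k$-th roots. Then $H^i_Z(S/(f_j)_j,G)\to H^i_Z(S/(f_j^{1/p^k})_j,G)$ is injective for $i<d$ \cite[Lemma 4.1.11]{CS24}.
\item[(3)] Suppose that a sequence $\underline a$ is regular in $S$ and in an $S$-algebra $S'$ and that $S/(\underline a)\to S'/(\underline a)$ is bijective. Then $R\Gamma_{V(\underline a)}(S,G)\cong R\Gamma_{V(\underline a)}(S',G)$ \cite[Theorem 5.4.4]{CS24}.
\item[(4)] If $S$ is perfectoid, then so is the $p$-adic completion of a quotient of $S$ by compatible systems of $p$-power roots. So is the completion of $S$ along an ideal generated by finitely many elements that have compatible $p$-power roots \cite[Proposition 2.1.11 (c), (e)]{CS24}.
\end{enumerate}
\end{pp}

\begin{pp}\label{B}\textbf{The algebra $B$.}
Suppose that $A$ has residue characteristic $p>0$ and satisfies \eqref{star}. Then there is a perfectoid big Cohen--Macaulay $A$-algebra $B$ in which each element of $A$ has compatible $p$-power roots and for which
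\[
H^n_\fm(A,\cO)\hookrightarrow H^n_\fm(B,\cO).
\]
Indeed, if $A$ is an $\bF_p$-algebra, then its perfection works, being a direct limit of copies of the Cohen--Macaulay ring $A$ along the Frobenius. Otherwise $A$ is a BCM-rational domain of mixed characteristic, and we take any perfectoid big Cohen--Macaulay algebra over its absolute integral closure. Such algebras exist by \cite{And20}, see also \cite[\S2.1]{MS21}.

The sequence $f_1,\dots,f_c$ is regular in $A$ and in $B$. Its connecting maps embed $H^d_\fm(R,\cO)$ into $H^n_\fm(A,\cO)$, compatibly with their analogues for $B$. Moreover, the monomials of degree $k$ in the $f_j$ form a basis both of $I^k/I^{k+1}$ over $R$ and of $I^kB/I^{k+1}B$ over $B/IB$. Therefore
\begin{equation}\label{inj}
H^d_\fm(I^k/I^{k+1})\hookrightarrow H^d_\fm(I^kB/I^{k+1}B),
\end{equation}
and both modules have vanishing $H^i_\fm$ for $i<d$.
\end{pp}

\begin{prop}\label{Bvanish}
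For $B$ as in \textup{\S\ref{B}} and a commutative, finite, flat $A$-group $G$ of $p$-power order,
\[
H^i_\fm(B,I^kB;G)=0\quad\text{for}\quad i\le d\quad\text{and}\quad k\ge1.
\]
\end{prop}

\begin{proof}
The third term of \eqref{def} for $B$ lies in degrees $\ge d$. Thus the transition maps are injective in degrees $\le d$, and we may assume that $k=1$. Since $d<n$, by \S\ref{inputs} (1) we have $H^i_\fm(B,G)=0$ for $i\le d$. It remains to show that $H^i_\fm(B/IB,G)=0$ for $i<d$.

Complete $f_1,\dots,f_c$ to a system of parameters by a sequence $\underline a=(a_1,\dots,a_d)$, and set
\[
B_\infty=B/(f_1^{1/p^\infty},\dots,f_c^{1/p^\infty}).
\]
By \S\ref{inputs} (2) and a passage to the direct limit, it suffices to show that $H^i_\fm(B_\infty,G)=0$ for $i<d$. By \cite[Tag 07DV]{SP}, the sequence $\underline a$ is regular in $B_\infty$. It stays regular in the $(\underline a)$-adic completion $\widehat B_\infty$, with the same quotient \cite[Theorem 8.5.1]{BH98}. So \S\ref{inputs} (3) allows us to replace $B_\infty$ by $\widehat B_\infty$.

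A power of $p$ lies in $(\underline a)B_\infty$, so $\widehat B_\infty$ is also the $(p,\underline a)$-adic completion of the $p$-adic completion $D$ of $B_\infty$. By \S\ref{inputs} (4), the ring $D$ is perfectoid. In a perfectoid ring, a unit multiple of $p$ has compatible $p$-power roots, and every element is congruent modulo $p$ to one that does \cite[\S2.1.2]{CS24}. By \S\ref{inputs} (4) again, $\widehat B_\infty$ is perfectoid, and \S\ref{inputs} (1) gives the vanishing.
\end{proof}

\subsection{Removing the thickening}

\begin{prop}\label{delta}
For a commutative, finite, flat $A$-group $G$ and $k\ge1$, the map
\[
\delta\colon H^i_\fm(A,I^k;G)\to H^i_\fm(\fg\otimes_AI^k/I^{k+1})
\]
vanishes for $i<d$. If $A$ satisfies \eqref{star} or if $G$ is \'etale, then it also vanishes for $i=d$.
\end{prop}

\begin{proof}
The target is zero if $i<d$ or if $G$ is \'etale. After decomposing $G$ into primary factors, we are left with the case when $i=d$, the residue characteristic is $p>0$, the order of $G$ is a power of $p$, and \eqref{star} holds. The target is then a submodule of $\Lie(E^0)\otimes_AH^d_\fm(I^k/I^{k+1})$, and likewise over $B$. By \eqref{inj}, it injects into $H^d_\fm(\fg\otimes_AI^kB/I^{k+1}B)$. The composite of $\delta$ with this injection factors through $H^d_\fm(B,I^kB;G)$, which vanishes by Proposition \ref{Bvanish}.
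\end{proof}

By the long exact sequence of relative cohomology, the following is a restatement of Theorem \ref{lefschetz}.

\begin{thm}\label{lefschetz-pf}
Let $(A,\fm)$ be an excellent Cohen--Macaulay local ring, let $I\subset\fm$ be generated by a regular sequence, and suppose that the local rings of $\Spec(A)\setminus V(I)$ are complete intersections. For a commutative, finite, flat $A$-group $G$, we have $H^i_\fm(A,I;G)=0$ for $i<\dim(A/I)$. If $A$ satisfies \eqref{star} or if $G$ is \'etale, then this also holds for $i=\dim(A/I)$.
\end{thm}

\begin{proof}
We may assume that $I\ne0$ and, as in the proof of Theorem \ref{affine-pf}, that $A$ is complete. In the indicated degrees, the system $\{H^i_\fm(A,I^k;G)\}_{k\ge1}$ has surjective transition maps by \eqref{def} and Proposition \ref{delta}. It is pro-zero by Corollary \ref{several}, so all its terms vanish.
\end{proof}

\section{Consequences for Picard and Brauer groups}

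We apply the preceding results with $G=\mu_m$ to prove Theorem \ref{picbr} in \S\ref{sec:pic}, and we treat degeneracy loci in \S\ref{sec:det}.

\subsection{Lefschetz theorems in dimensions $3$ and $4$}\label{sec:pic}

We keep the notation $A$, $I$, $R$, $c$, $d$ of \S\ref{sec:critical}, assume that $d\ge3$, and set $U_k=U_{A/I^k}$. We let $W$ range over the open neighborhoods of $U_R$ in $U_A$. The complement of $W$ in $\Spec(A)$ meets $V(I)$ only at $\fm$, so it has dimension $\le c$ and codimension $\ge d$. The following lemma is a case of the algebraization theory of \cite{SGA2}. We include a proof because $I$ need not be principal.

\begin{lem}\label{alg}
We have $\varinjlim_W\Pic(W)\xrightarrow{\sim}\varprojlim_k\Pic(U_k)$. The maps $\Pic(U_{k+1})\to\Pic(U_k)$ are injective, and they are bijective if $d\ge4$.
\end{lem}

\begin{proof}
The $R$-modules $I^k/I^{k+1}$ are free and $H^j(U_R,\cO)=0$ for $0<j<d-1$. This gives the second assertion. It also shows that $\Gamma(U_k,\cO)=A/I^k$ and that a trivialization over $U_k$ of a line bundle on $U_{k+1}$ lifts to $U_{k+1}$.

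Suppose that a line bundle $L$ on $W$ is trivial on $U_R$. Compatible trivializations over the $U_k$ give a map $\Gamma(W,L)\to\varprojlim_k A/I^k=A$. Since $W$ is quasi-affine, we obtain a map $L\to\cO_W$ that is bijective near $U_R$. This proves the injectivity in the first assertion.

For the surjectivity, let $(L_k)$ be a compatible system of line bundles on the $U_k$. Set $M=\varprojlim_k\Gamma(U_k,L_k)$ and $F^k=\Ker(M\to\Gamma(U_k,L_k))$. The bundle $L_1$ has depth $d-1\ge2$ at the closed points of $U_R$, so $H^j(U_R,L_1)$ is finite over $R$ for $j=0,1$ \cite[expos\'e VIII, corollaire 2.3]{SGA2}. For these $j$, the module
\[
\textstyle\bigoplus_kH^j(U_R,I^kL_{k+1})\cong H^j(U_R,L_1)\otimes_R\mathrm{gr}_I(A)
\]
is therefore finite over $\mathrm{gr}_I(A)$. By \cite[chapitre 0, proposition 13.7.7]{EGA3}, this finiteness implies that the system $\{\Gamma(U_k,L_k)\}_k$ is Mittag-Leffler, that $M$ is finite over $A$, and that the $F^k$ define the $I$-adic topology on $M$.

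For $g\in\fm$, the transition maps of this system become surjective after inverting $g$. Thus the Mittag-Leffler property gives $(M/F^k)[1/g]\cong\Gamma(U_k,L_k)[1/g]$. We apply this to a $k'\geq k$ with $F^{k'}\subset I^kM$ and reduce modulo $I^k$ to get $\widetilde M|_{U_k}\cong L_k$. By the local criterion of flatness, $\widetilde M$ is then invertible near $U_R$.
\end{proof}

\begin{thm}\label{pic-pf}
If $A$ satisfies \eqref{star}, then
\[
\bigl(\varinjlim\nolimits_W\Pic(W)\bigr)_\tors\xrightarrow{\ \sim\ }\Pic(U_R)_\tors.
\]
In particular, if $A$ is also normal, then $\Pic(U_R)_\tors$ embeds into $\Cl(A)$.
\end{thm}

\begin{proof}
By Lemma \ref{alg}, it suffices to lift each torsion line bundle on $U_R$ to every $U_k$. By the Kummer sequence, it suffices to lift $\mu_m$-torsors from $U_k$ to $U_{k+1}$. For $G=\mu_m$, the obstruction lies in $H^2(U_R,\fg\otimes I^k/I^{k+1})$. This group injects into $H^3_\fm(\fg\otimes I^k/I^{k+1})$ because $\fg$ lies in degrees $0$ and $1$. Up to sign, the resulting obstruction map is the composite
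\[
H^1(U_k,G)\to H^2_\fm(A/I^k,G)\to H^3_\fm(A,I^k;G)\xrightarrow{\ \delta\ }H^3_\fm(\fg\otimes I^k/I^{k+1}).
\]
Since $3\le d$, it vanishes by Proposition \ref{delta}. For normal $A$, we have $\Pic(W)\subset\Cl(W)=\Cl(A)$, which gives the last assertion.
\end{proof}

\begin{thm}\label{br-pf}
Suppose that $A$ satisfies \eqref{star} and that the local rings of $\Spec(A)\setminus V(I)$ are complete intersections. Then $\Pic(U_A)\to\Pic(U_R)$ is injective with torsion free cokernel. If $d\ge4$, then this map and $\Br(U_A)\to\Br(U_R)$ are bijective.
\end{thm}

\begin{proof}
Since $A$ is Henselian local, for a commutative, smooth, affine $A$-group $E$ the map $H^i(A,E)\to H^i(R,E)$ is surjective for $i=0$ and bijective for $i>0$ \cite[th\'eor\`eme 11.7]{Gro68}. So the fiber of $R\Gamma(A,\mu_m)\to R\Gamma(R,\mu_m)$ lies in degrees $0$ and $1$. By Theorem \ref{lefschetz-pf}, the fiber of $R\Gamma(U_A,\mu_m)\to R\Gamma(U_R,\mu_m)$ then has no cohomology in degrees $2,\dots,d-1$. Hence
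\[
H^1(U_A,\mu_m)\twoheadrightarrow H^1(U_R,\mu_m)\quad\text{and}\quad H^2(U_A,\mu_m)\hookrightarrow H^2(U_R,\mu_m),
\]
and the second map is bijective if $d\ge4$. By the Kummer sequence, $\Pic(U_A)\to\Pic(U_R)$ is surjective on $m$-torsion and injective modulo $m$ for every $m>0$, so its cokernel is torsion free. It is injective by Lemma \ref{alg}, since $A$ has depth $\geq 2$ along $U_A\setminus W$.

If $d\ge4$, then the local rings at the points of $U_A\setminus W$ are complete intersections of dimension $\ge4$, so they are parafactorial \cite[expos\'e XI, th\'eor\`eme 3.13]{SGA2}. Thus $\Pic(U_A)\cong\Pic(W)$, and Lemma \ref{alg} gives $\Pic(U_A)\cong\Pic(U_R)$. The claim about Brauer groups now follows from the Kummer sequence.
\end{proof}

\subsection{Gabber's conjecture for degeneracy loci}\label{sec:det}

A degeneracy locus of expected codimension is cut out by a regular sequence in the generic one. To apply Theorem \ref{pic-pf}, we collect the relevant properties of the latter, which are classical before completion.

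\begin{lem}\label{generic}
Let $Q$ be a complete regular local ring. Let $X$ be a generic matrix and $J(X)$ its ideal of minors as in Theorem \textup{\ref{det} (i)}, or a generic alternating matrix and its ideal of Pfaffians as in Theorem \textup{\ref{det} (ii)}. The ring $A=Q[[X]]/J(X)$ is normal and Cohen--Macaulay, satisfies \eqref{star}, and has a torsion free class group.
\end{lem}

\begin{proof}
If $\rho=0$, then $A=Q$, so we assume that $\rho\geq 1$. The ring $A_0=Q[X]/J(X)$ is $Q$-flat with geometrically normal, Cohen--Macaulay fibers of the expected dimension \cite{BV88,KL80}. So its completed local ring $A$ is normal and Cohen--Macaulay. If the residue field $k$ has characteristic $p>0$, then $A\otimes_Qk$ is $F$-rational by \cite[Theorem 7.14]{HH94} in case (i) and by \cite{Bae01} in case (ii). It is a quotient of $A$ by a regular sequence, so $A$ is BCM-rational \cite[\S3]{MS21}.

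Let $\Gr$ be the Grassmannian over $Q$ of quotients $\cQ$ of $\cO^r$ of rank $\rho$ in case (i) and of rank $2\rho$ in case (ii). Set $\cE=\cQ^{\oplus s}$ and $\cE=\bigwedge^2\cQ$, respectively. The scheme $Y_0=\Spec_{\Gr}(\Sym\cE)$ parametrizes quotients $\cQ$ equipped with a map to $\cO^s$, respectively, with an alternating form. It is projective over $A_0$. Its base change $Y$ to $A$ is regular because $A_0\to A$ is a regular map. The map $Y\to\Spec(A)$ is an isomorphism over the open $V$ on which $X$ has the largest allowed rank. The complement of $V$ in $\Spec(A)$ has codimension $\ge2$, so
\[
\Pic(Y)\twoheadrightarrow\Pic(V)\cong\Cl(A).
\]

The closed fiber of $Y$ over $A$ is $\Gr_k$, and its conormal bundle is $\cO^{\dim Q}\oplus\cE$. The symmetric powers of this bundle are filtered by Schur functors of $\cQ$ \cite{ABW82,Bof91}, so their $H^1$ vanishes by Kempf's theorem \cite[II.4.5]{Jan03}. By the Grothendieck existence theorem, $\Pic(Y)\to\Pic(\Gr_k)$ is then injective. Thus $\Pic(Y)$ is infinite cyclic, generated by $\det\cQ$.

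In case (i), the complement of $V$ in $Y$ is the locus where $\cQ\to\cO^s$ drops rank. It has codimension $s-\rho+1\ge2$, so $\Cl(A)\cong\bZ$. In case (ii), the Pfaffian of the form on $\cQ$ trivializes $\det\cQ$ over $V$, so $\Cl(A)=0$.
\end{proof}

\begin{thm}\label{det-pf}
For $R$ as in Theorem \textup{\ref{det}}, we have $\Pic(U_R)_\tors=0$.
\end{thm}

\begin{proof}
Let $\varphi$ be the matrix over $Q$ that defines $J$. If an entry of $\varphi$ is a unit, then row and column operations give a smaller matrix that defines the same ideal, with $\rho$ decreased by $1$ and with the same expected height. So we may assume that the entries lie in the maximal ideal. For $A$ as in Lemma \ref{generic}, we then have
\[
\widehat R\cong A/(X-\varphi).
\]
By the assumption on the height of $J$, the independent entries of $X-\varphi$ form a part of a system of parameters of $A$, so they form a regular sequence. Theorem \ref{pic-pf} and Lemma \ref{generic} show that $\Pic(U_{\widehat R})$ is torsion free. Since $R$ has depth $\ge2$, a line bundle on $U_R$ is trivial if and only if its module of global sections is free, and this may be checked over $\widehat R$. Hence $\Pic(U_R)\subset\Pic(U_{\widehat R})$.

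For the last assertion of Theorem \ref{det}, a Cohen--Macaulay ideal of height $2$ is of type (i) by the Hilbert--Burch theorem, and a Gorenstein ideal of height $3$ is of type (ii) by the Buchsbaum--Eisenbud theorem \cite[Theorems 1.4.17 and 3.4.1]{BH98}.
\end{proof}

Passing to cones, as in \cite[\S7.2]{CS24} for complete intersections, gives a global consequence with no assumption on singularities.

\begin{cor}
Let $X$ be a closed subscheme of dimension $\ge2$ of a projective space over a field. If $X$ is arithmetically Cohen--Macaulay of codimension $2$ or arithmetically Gorenstein of codimension $3$, then $\Pic(X)/(\bZ\cdot[\cO(1)])$ is torsion free.
\end{cor}

\begin{proof}
Let $R$ be the local ring at the vertex of the cone over $X$. If a line bundle $L$ on $X$ becomes trivial on $U_R$, then the graded module $\bigoplus_{j\in\bZ}\Gamma(X,L(j))$ is free of rank $1$ at the vertex. It is then free as a graded module, so $L$ is a power of $\cO(1)$. Thus $\Pic(X)/(\bZ\cdot[\cO(1)])$ embeds into $\Pic(U_R)$, and Theorem \ref{det-pf} applies.
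\end{proof}

\end{document}
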